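\documentclass[11pt]{amsart}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\BC}{{\mathbb C}}
\newcommand{\BH}{{\mathbb H}}
\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\BT}{{\mathbb T}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CK}{{\mathcal K}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CN}{{\mathcal N}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CP}{{\mathcal P}}
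\newcommand{\bN}{\overline{\CN}}
\newcommand{\bP}{\overline{\CP}}
\newcommand{\Fg}{{\mathfrak g}}
\newcommand{\FX}{{\mathfrak X}}
\newcommand{\ptau}{{}^{\mathfrak p}\tau}
\newcommand{\pH}{{}^{\mathfrak p}\CH}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Av}{Av}

\title[Perverse equals Hodge for abelian fibrations]{Perverse equals Hodge for $\delta$-regular abelian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X\to B$ be a $\delta$-regular abelian fibration between smooth complex varieties, with arbitrary singular fibers. We prove that its perverse filtration is the shifted Hodge filtration of the quotient of $X$ by the translation vector fields. Each perverse cohomology sheaf of the fibration is thereby an explicit complex of coherent sheaves. No symplectic form is needed, and in the Lagrangian case we recover the perverse--Hodge symmetry of Shen--Yin and Schnell. The theorem applies to the Hilbert schemes of points of all elliptic surfaces.
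\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $f:X\to B$ be a flat projective morphism of smooth complex varieties, and put $r=\dim B$. The truncations $\ptau_{\le k+r}Rf_*\BC_X$ define the perverse filtration
\[
P_0H^d(X,\BC)\subset P_1H^d(X,\BC)\subset\cdots\subset H^d(X,\BC).
\]
It is called \emph{multiplicative} if $P_k\cup P_{k'}\subset P_{k+k'}$. A Hodge filtration always has the corresponding property, because it comes from a filtration on an algebra of differential forms. The perverse filtration has no such origin in general, and it is often not multiplicative. In this paper we show that for $\delta$-regular abelian fibrations it is in fact a Hodge filtration.

\subsection{Motivation from multiplicativity}
The $P=W$ conjecture of de Cataldo, Hausel and Migliorini \cite{dCHM} identifies the perverse filtration of the Hitchin system with a weight filtration. It is now a theorem \cite{MS,HMMS,MSY1}; see \cite{Su} for general reductive groups. Its first surprising consequence was multiplicativity, which raised the question of what geometry is responsible for it.

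One answer uses the symplectic form. For a Lagrangian fibration of a compact hyper-K\"ahler variety, Shen and Yin \cite{SY1} proved that the perverse numbers equal the Hodge numbers, and deduced multiplicativity from their proof. They conjectured a sheaf-theoretic form of this symmetry \cite{SY2}, which Schnell \cite{Sch} proved for Lagrangian fibrations that need not be compact.

The symplectic form cannot be the whole explanation. For a fibered surface $S\to C$, Zhang \cite{Z2} proved that the perverse filtration of $S^{[2]}\to C^{(2)}$ is multiplicative exactly when the fibers have genus one, whatever the canonical class of $S$. Multiplicativity was later proved by Maulik, Shen and Yin \cite{MSY1} for abelian fibrations with a good Fourier--Mukai dual, and by Wang, Wang and Yu \cite{WWY} for Ng\^o fibrations with $\dim X=2r$. Both proofs show that an obstruction vanishes in the derived category. We look instead for a ``perverse equals Hodge'' theorem that holds in this generality.

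\subsection{The Hodge filtration of the orbit stack}
We work with \emph{$\delta$-regular fibrations} in the sense of Ng\^o \cite{N}. These carry an action of a smooth commutative group scheme $G\to B$ whose affine part has dimension $\ge i$ only in codimension $\ge i$; see Definition \ref{reg}. The fibers may be reducible or non-reduced, and their dimension $g$ need not equal $r$. Examples are the ordinary and logarithmic Hitchin systems with smooth total space \cite{dCFFM}, and the Hilbert schemes in Section \ref{sec:hilb}.

The Lie algebra $\Fg$ of $G$ is a vector bundle on $B$ that acts on $X$ by commuting vector fields. Let
\[
\FX=[X/\Fg]
\]
be the stack of infinitesimal orbits. Its ring of functions is the Chevalley--Eilenberg complex $\wedge^\bullet f^*\Fg^\vee$. It has the same de Rham cohomology as $X$, but it has dimension $r$, and its complexes of holomorphic forms $\Omega^w_\FX$ define a different Hodge filtration $F^w=\Omega_\FX^{\ge w}$. All of this is written out in Section \ref{sec:weil}. Our main theorem is:

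\begin{thm}[Theorem \ref{main}]\label{A}
Let $f:X\to B$ be a $\delta$-regular fibration.
\begin{enumerate}
\item The perverse truncations of $Rf_*\BC_X$ are the steps of Deligne's shifted filtration (d\'ecalage) of the Hodge filtration on $Rf_*\Omega^\bullet_\FX$.
\item The perverse cohomology sheaves of $f$ are the complexes of coherent sheaves
\[
\pH^{k+r}(Rf_*\BC_X)\cong\Big[R^kf_*\CO_\FX\xrightarrow{d}R^kf_*\Omega^1_\FX\xrightarrow{d}R^kf_*\Omega^2_\FX\to\cdots\Big][r].
\]
\item Over every Stein open set $U\subset B$, the Hodge to de Rham spectral sequence of $\FX$ degenerates at $E_2$, and
\[
P_kH^d(X_U,\BC)=F^{d-k}H^d_{\mathrm{dR}}(\FX_U).
\]
\end{enumerate}
\end{thm}

For an abelian scheme acting on itself, (2) is the de Rham complex of the Gauss--Manin connection. The point is that the same formula stays correct along every singular fiber, and that it produces the summands with smaller support as well. Part (3) applies to a whole Hitchin space, and also to a neighborhood of one fiber.

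\begin{cor}[Corollary \ref{mult}, \ref{chern}]\label{B}
For a $\delta$-regular fibration, $Rf_*\BC_X$ with its perverse truncations is represented by a canonical filtered sheaf of commutative differential graded algebras. In particular, the perverse filtration is multiplicative. If the action of $\Fg$ lifts to a vector bundle $E$, then $c_k(E)\in P_kH^{2k}(X,\BC)$.
\end{cor}

Multiplicativity in the derived category is due to \cite{MSY1,WWY} in the cases recalled above. The filtered algebra and Theorem \ref{A} are new, to our knowledge, even for Lagrangian fibrations. We do not treat singular total spaces. We also do not obtain a multiplicative \emph{splitting}, which does not exist in this generality \cite{BMSY}; see \cite{MSY2} for the Lagrangian case.

\subsection{Koszul sheaves}
Let $\CP_k$ be the filtered $\cD_B$-module corresponding to $\pH^{k+r}(Rf_*\BC_X)$. The \emph{perverse--Hodge complexes} of \cite{SY2} are, up to a shift,
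\[
\CG_{k,p}=\gr_F^p\DR(\CP_k).
\]
We compute them without perverse sheaves. Contraction with the universal vector field gives a Koszul complex, and hence graded coherent sheaves
\begin{equation}\label{M}
\CM_h=R^hf_*\big(\cdots\to\Omega^2_X\otimes\Sym\Fg^\vee\to\Omega^1_X\otimes\Sym\Fg^\vee\to\CO_X\otimes\Sym\Fg^\vee\big)
\end{equation}
on the total space of $\Fg$. Here $\Omega^p_X\otimes\Sym^j\Fg^\vee$ has cohomological degree $-p$ and grade $p+j$.

\begin{thm}[Theorem \ref{koszul}]\label{C}
Let $f$ be a weak abelian fibration. Then $f$ is $\delta$-regular if and only if every nonzero $\CM_h$ is Cohen--Macaulay of dimension $r$. In that case the derived restriction of $\CM_h$ to the zero section is
\[
\mathbf L0^*\CM_h\cong\bigoplus_p\CG_{p+h,p}[p],
\]
where the $p$-th summand has grade $p$.
\end{thm}

This is the form of the perverse--Hodge symmetry that survives without a symplectic form. When $f$ is Lagrangian, $\CM_h$ is a twist of $\gr_F\CP_{r+h}$, and Theorem \ref{C} becomes the symmetry of Shen--Yin and Schnell (Corollary \ref{sym}).

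The main input is Theorem \ref{exact}, a version of Ng\^o's freeness theorem \cite[Section 7]{N} that sees the Hodge filtration and holds at every point of the base. The circle actions coming from $G_b$ exist only near $b$, and they do not act by morphisms of Hodge modules. We show that they are nevertheless strict in the abelian directions, by taking nearby and vanishing cycles until only mixed Hodge structures remain.

Several tools come from elsewhere. Koszul complexes of vector fields go back to Carrell and Lieberman \cite{CL}. The passage from $\delta$-regularity to Cohen--Macaulay sheaves follows Arinkin and Fedorov \cite{AF}. Koszul duality for $\gr_F\CP_k$ is central in \cite{Sch}, and relative hard Lefschetz is used to bound amplitudes in \cite{Sch,WWY}.

\subsection{Hilbert schemes of fibered surfaces}
Zhang proved that multiplicativity for $S^{[n]}\to C^{(n)}$, with $n\ge2$, forces $S\to C$ to be elliptic. He proved the converse for $n=2$, for Hitchin-type fibrations, and for projective surfaces with numerically trivial canonical class \cite{Z1,Z2}. He expected it in general \cite[Remark 4.10]{Z2}.

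\begin{thm}[Theorem \ref{hilb}]\label{D}
Let $S\to C$ be a proper surjective morphism with connected fibers from a smooth quasi-projective surface to a smooth curve. For $n\ge2$ the following are equivalent.
\begin{enumerate}
\item The general fiber of $S\to C$ has genus one.
\item $\pi_n:S^{[n]}\to C^{(n)}$ is a $\delta$-regular fibration for some group scheme.
\item The perverse truncations of $R\pi_{n*}\BC$ are represented by a filtered sheaf of commutative differential graded algebras.
\item The perverse filtration associated with $\pi_n$ is multiplicative.
\end{enumerate}
\end{thm}

Multiple fibers and non-minimal surfaces are allowed. With the group scheme constructed in Section \ref{sec:hilb}, one can also deduce (1)$\Rightarrow$(4) from \cite{WWY}.

\subsection{Outline}
Section 2 defines the de Rham algebra of $\FX$ and collects the results on Hodge modules that we use. Section 3 proves the filtered freeness theorem and Theorem \ref{C}. Section 4 proves Theorem \ref{A}. Section 5 contains the applications.

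\section{Abelian fibrations}
\subsection{$\delta$-regular fibrations}
\begin{defn}\label{reg}
A \emph{weak abelian fibration} consists of the following data.
\begin{enumerate}
\item A flat projective surjection $f:X\to B$ of smooth connected quasi-projective varieties, with connected fibers of dimension $g$.
\item A smooth separated commutative group scheme $G\to B$ of finite type, with connected fibers of dimension $g$, acting on $X$ over $B$ with affine stabilizers.
\end{enumerate}
Let $G_b^{\mathrm{aff}}\subset G_b$ be the maximal connected affine subgroup, let $G_b^{\mathrm{ab}}$ be the quotient abelian variety, and put $\delta(b)=\dim G_b^{\mathrm{aff}}$. The fibration is \emph{$\delta$-regular} if $\{b\mid\delta(b)\ge i\}$ has codimension at least $i$ for all $i$.
\end{defn}

\noindent{\bf Convention.} Sheaves are taken in the analytic topology. We put $r=\dim B$ and $\Fg=\Lie(G/B)$. Repeated indices $a$ are summed. For local coordinates $t_1,\dots,t_r$ on $B$ we write $f_i=t_i\circ f$.

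\medskip
A local section $\xi$ of $\Fg$ defines a holomorphic vector field on $X$ with $df_i(\xi)=0$, and these vector fields commute. Let $\CA$ be the direct image under $f$ of the sheaf of smooth complex differential forms on $X$. It represents $Rf_*\BC_X$. We write $\iota_\xi$ for contraction and $L_\xi=d\iota_\xi+\iota_\xi d$ for the Lie derivative on $\CA$.

\subsection{The de Rham algebra of the orbit stack}\label{sec:weil}
Let $\CO_\FX$ be the graded algebra $\wedge^\bullet f^*\Fg^\vee$ with the Chevalley--Eilenberg differential. Let $\Omega^w_\FX$ be its complex of $w$-forms. We use the stack $\FX$ only through these complexes of sheaves on $X$. Taking Dolbeault resolutions and applying $f_*$ gives a sheaf $\CK$ of bigraded commutative algebras on $B$, with two anticommuting differentials.

Locally this is the BRST model of equivariant cohomology \cite{K}. Choose a frame $\xi_1,\dots,\xi_g$ of $\Fg$ with dual frame $\theta^1,\dots,\theta^g$. Let $u^a$ be the de Rham differential of $\theta^a$. The $\theta^a$ are odd and the $u^a$ are even. Then
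\begin{equation}\label{weil}
\CK=\CA[\theta,u],\qquad d_0=\bar\partial+\theta^aL_a-u^a\iota_a,\qquad d_1=\partial+u^a\frac{\partial}{\partial\theta^a}.
\end{equation}
If $\alpha$ has type $(p,q)$, then $\alpha\,\theta^Iu^J$ lies in $\CK^{w,k}$ with
\[
w=p+|J|,\qquad k=q+|I|+|J|.
\]
We call $w$ the \emph{level}. The differential $d_0$ is $\CO_B$-linear and raises $k$, while $d_1$ raises $w$. The Hodge filtration $F^w\CK$ is the part of level at least $w$. Setting $\theta=u=0$ defines a global morphism of differential graded algebras $\CK\to\CA$.

\begin{lem}\label{contract}
The map $\CK\to\CA$ is locally a homotopy equivalence of differential graded $\Omega_B^\bullet$-modules.
\end{lem}

\begin{proof}
The Cartan relations give
\begin{equation}\label{MQ}
d_0+d_1=e^{\theta^a\iota_a}\Big(d+u^a\frac{\partial}{\partial\theta^a}\Big)e^{-\theta^a\iota_a}.
\end{equation}
The complex $(\BC[\theta,u],u^a\partial/\partial\theta^a)$ contracts onto $\BC$.
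\end{proof}

The sheaf $R^kf_*\Omega^w_\FX=\CH^k(\CK^{w,\bullet},d_0)$ is coherent. Indeed, filtering by $|I|+|J|$ reduces this to Grauert's theorem for finitely many vector bundles.

\begin{defn}\label{dec}
Let $\CE_k$ be the complex $(R^kf_*\Omega^\bullet_\FX,d_1)$, with the $w$-th term in degree $w$. The \emph{shifted Hodge filtration} of $\CK$ is
\[
\CK_{\le k}=\bigoplus_{i<k}\CK^{\bullet,i}\ \oplus\ \ker\big(d_0:\CK^{\bullet,k}\to\CK^{\bullet,k+1}\big).
\]
\end{defn}

This is the d\'ecalage of $F$ in the sense of \cite[1.3.3]{D}, indexed increasingly. It is exhaustive, and $\CK_{\le-1}=0$. Since $d_0$ is a derivation,
\begin{equation}\label{prod}
\CK_{\le k}\cdot\CK_{\le k'}\subset\CK_{\le k+k'}.
\end{equation}
There is a natural surjection of differential graded $\Omega_B^\bullet$-modules
\begin{equation}\label{row}
\CK_{\le k}/\CK_{\le k-1}\to\CE_k[-k],
\end{equation}
whose kernel is the cone of an isomorphism. The complex $\CE_k$ is bounded, because $\CK^{w,k}=0$ for $w>\dim X+k$.

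\subsection{Hodge modules}
For a differential graded $\Omega^\bullet_B$-module $E$, let $E_\cD=E\otimes_{\CO_B}\cD_B$, with differential $d\otimes1+\sum dt_i\otimes\partial_i$. This is a complex of right $\cD_B$-modules. The functor $E\mapsto E_\cD$ preserves short exact sequences, and
\begin{equation}\label{induced}
E_\cD\otimes^{\mathbf L}_{\cD_B}\CO_B\cong E;
\end{equation}
see \cite[Section 2.2]{S1}. The complex $\CA_\cD$ computes the $\cD$-module direct image. Let $\CN$ be the corresponding complex of left modules, shifted by $r$. In coordinates,
\[
\CN^k=\CA^{k+r}[\partial_1,\dots,\partial_r],\qquad d_\CN=d-\sum_i\partial_i\,df_i\wedge.
\]
Give $\alpha\,\partial^I$ level $p-r-|I|$ when $\alpha$ has type $(p,q)$, and let $F^p\CN$ be the part of level at least $p$. Put
\[
\CP_k=\CH^k(\CN),\qquad \bN=\gr_F\CN,\qquad\bP_k=\gr_F\CP_k.
\]
We place the de Rham complex $\DR(M)=\Omega_B^\bullet\otimes M$ of a left module in degrees $0,\dots,r$, and give $dt_i$ level one. For a graded $\Sym T_B$-module, $\DR$ denotes the corresponding Koszul complex. Thus
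\[
\CG_{k,p}=\big[\gr^p_F\CP_k\to\Omega^1_B\otimes\gr_F^{p-1}\CP_k\to\cdots\to\Omega^r_B\otimes\gr_F^{p-r}\CP_k\big]
\]
is the part of level $p$ in $\DR(\bP_k)$. Setting $\partial_i=0$ in $\Omega^r_B\otimes\CN$ gives a filtered quasi-isomorphism
\begin{equation}\label{aug}
\DR(\CN)\to\CA,
\end{equation}
which is $\CO_B$-linear on the graded pieces.

\begin{thm}[{\cite[Th\'eor\`eme 5.3.1]{S1}}]\label{saito}
\leavevmode
\begin{enumerate}
\item The maps $\CH^k(F^p\CN)\to\CP_k$ are injective, so $\CH^k(\bN)=\bP_k$. The filtered module $\CP_k$ underlies a pure Hodge module, and $\DR(\CP_k)[r]\cong\pH^{k+r}(Rf_*\BC_X)$.
\item Relative hard Lefschetz gives $\CG_{k,p}\cong\CG_{2g-k,\,p+g-k}$.
\item The decomposition theorem gives $Rf_*\Omega^p_X[-p]\cong\bigoplus_k\CG_{k,p}[-k]$.
\end{enumerate}
\end{thm}

\begin{cor}\label{amp}
The complex $\CG_{k,p}[p]$ is perfect, of Tor-amplitude in $[-g,0]$.
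\end{cor}

\begin{proof}
Since $f$ is flat and proper of relative dimension $g$, each $Rf_*\Omega_X^{p'}$ is perfect of Tor-amplitude in $[0,g]$. So is its summand $\CG_{k',p'}[p'-k']$. Take $k'=2g-k$ and $p'=p+g-k$, so that $p'-k'=p-g$.
\end{proof}

The operators $\iota_\xi$ and $L_\xi$ act on $\CN$ coefficientwise. They are $\cD_B$-linear and compatible with \eqref{aug}. They satisfy $L_\xi=d_\CN\iota_\xi+\iota_\xi d_\CN$, because $df_i(\xi)=0$. Contraction lowers the level by one, and $L_\xi$ preserves it. Hence $\iota_\xi$ anticommutes with the differential of $\bN$, and induces $\Sym T_B$-linear maps
\[
\iota_\xi:\bP_k\to\bP_{k-1}
\]
of level $-1$.

\section{Vector fields and Hodge modules}
\subsection{A criterion for filtered exactness}
Fix $b\in B$. After shrinking $B$ in the Zariski topology, choose regular functions $t_1,\dots,t_r$ that are \'etale coordinates and have $b$ as their only common zero.

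Let $(M,F)$ underlie a mixed Hodge module, and let $t$ be one of the coordinates. Let $V^\bullet M$ be the Kashiwara--Malgrange filtration, indexed so that $t\partial_t-\alpha$ is nilpotent on $\gr_V^\alpha M$. Every $\cD$-linear map preserves it. By \cite[Section 3.2]{S1} and \cite[Section 2]{S2}, the maps
\begin{align}
t&:F^pV^\alpha M\to F^pV^{\alpha+1}M&&(\alpha>-1),\label{V1}\\
\partial_t&:F^p\gr_V^\alpha M\to F^{p-1}\gr_V^{\alpha-1}M&&(\alpha<0)\label{V2}
\end{align}
are bijective. Up to a fixed shift of the filtration, the nearby cycles $\psi_tM=\bigoplus_{-1<\alpha\le0}\gr_V^\alpha M$ and the unipotent vanishing cycles $\phi_tM=\gr_V^{-1}M$ underlie mixed Hodge modules on $\{t=0\}$. We let $\Psi$ stand for any of the $2^r$ composites
\[
\Psi=\Psi_r\circ\cdots\circ\Psi_1,\qquad\Psi_i\in\{\psi_{t_i},\phi_{t_i}\}.
\]
Thus $\Psi M$ is a filtered vector space. A filtered complex is \emph{filtered exact} if each step $F^p$ is exact.

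\begin{lem}\label{crit}
Let $M^\bullet$ be a bounded complex of filtered $\cD_B$-modules on an analytic neighborhood of $b$. Suppose that each term underlies a mixed Hodge module, up to a shift of its filtration. The differentials need only be $\cD_B$-linear and preserve $F$. If $\Psi M^\bullet$ is filtered exact for every $\Psi$, then the stalk $M_b^\bullet$ is filtered exact.
\end{lem}

\begin{proof}
The argument is modeled on Saito's strictness criterion \cite[Section 3.3]{S1}. Put $t=t_1$. By induction on $r$, the complexes $\psi_tM^\bullet$ and $\phi_tM^\bullet$ are filtered exact at $b$. We now pass to stalks at $b$. The complex $F^p\gr_V^\alpha M^\bullet$ is exact for all $p$ and $-1\le\alpha\le0$. By \eqref{V2}, it is exact for all $\alpha\le0$.

The terms of $C=F^pV^{>-1}M^\bullet$ are finitely generated $\CO_{B,b}$-modules. By \eqref{V1}, $t$ is injective on them, and $C/tC$ is an iterated extension of the complexes $F^p\gr_V^\alpha M^\bullet$ with $-1<\alpha\le0$. So $t$ is bijective on the cohomology of $C$, and $C$ is exact by Nakayama's lemma. Finally, $F^pM^\bullet/C$ is an increasing union of iterated extensions of the complexes $F^p\gr_V^\alpha M^\bullet$ with $\alpha\le-1$. Hence it is exact too.
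\end{proof}

\subsection{Exactness in the abelian directions}
The next theorem does not use $\delta$-regularity.

\begin{thm}\label{exact}
Let $f$ be a weak abelian fibration, and let $b\in B$. There is a vector space $\Xi$ of germs of sections of $\Fg$ at $b$, mapping isomorphically onto $\Lie G_b^{\mathrm{ab}}$, such that
\[
\cdots\xrightarrow{\iota_\xi}\bP_{k+1}\xrightarrow{\iota_\xi}\bP_k\xrightarrow{\iota_\xi}\bP_{k-1}\xrightarrow{\iota_\xi}\cdots
\]
is exact at $b$ for every nonzero $\xi\in\Xi$.
\end{thm}

\begin{proof}
\emph{Step 1: a compact torus action.} Put $\Gamma=H_1(G_b,\BZ)$, the kernel of $\exp:\Fg_b\to G_b$. The map $\exp:\Fg\to G$ is a local biholomorphism. So each $\gamma\in\Gamma$ extends uniquely to a germ of a section $\xi_\gamma$ with $\exp\xi_\gamma=1$. Extend $\gamma\mapsto\xi_\gamma$ linearly to $\Gamma_\BC$. Choose a ball $U\ni b$ on which these sections are defined and such that $H^1(X_U,\BC)=H^1(X_b,\BC)$. The compact torus $\BT=\Gamma_\BR/\Gamma$ acts on $X_U$ by biholomorphisms over $U$.

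For $\gamma\in\Gamma_\BC$, let $v_\gamma$ be the complexified fundamental vector field of this action. Its $(1,0)$-part is $\xi_\gamma$. Let $\Av$ denote averaging over $\BT$, and set
\[
T_\gamma=\iota_{v_\gamma}\circ\Av.
\]
This is a $\cD_B$-linear operator of degree $-1$ on $\CN|_U$. It has square zero, anticommutes with $d_\CN$, and sends $F^p$ into $F^{p-1}$. By Cartan's homotopy formula, $\BT$ acts trivially on $\CP_k$, and hence on $\bP_k$. Therefore $T_\gamma$ induces maps
\[
T_\gamma:F^p\CP_k\to F^{p-1}\CP_{k-1}
\]
whose associated graded map is $\iota_{\xi_\gamma}$.

A class $\alpha\in H^1(X_b,\BC)$ is represented by a closed $\BT$-invariant one-form on $X_U$. Wedge product with this form gives $\cD_B$-linear maps $\CP_k\to\CP_{k+1}$. The function $\iota_{v_\gamma}\alpha$ is a constant $\langle\alpha,\gamma\rangle$, the value on $\gamma$ of the pullback of $\alpha$ by any orbit map $G_b\to X_b$. Thus
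\begin{equation}\label{cliff}
T_\gamma\,\alpha+\alpha\,T_\gamma=\langle\alpha,\gamma\rangle.
\end{equation}

\emph{Step 2: a dual class in $F^1$.} Suppose that $\xi_\gamma(b)$ has nonzero image in $\Lie G_b^{\mathrm{ab}}$. We claim that $\langle\alpha,\gamma\rangle=1$ for some $\alpha\in F^1H^1(X_b,\BC)$, where $F$ is Deligne's Hodge filtration.

Let $\omega\in H^2(X_b,\BQ)$ be an ample class. Pull it back by the action $G_b\times X_b\to X_b$ and take the K\"unneth component in $H^1\otimes H^1$. This gives a morphism of mixed Hodge structures
\[
H_1(G_b,\BQ)\to H^1(X_b,\BQ)(1),\qquad\gamma'\mapsto\alpha_{\gamma'}.
\]
In particular, $\alpha_{\gamma'}\in F^1$ for $\gamma'\in F^0\Gamma_\BC$. Up to sign, $\langle\alpha_{\gamma'},\gamma\rangle$ is the value on $\gamma'\wedge\gamma$ of the pullback of $\omega$ by an orbit map.

Choose a closed orbit. It is an abelian variety, and it is isogenous to $G_b^{\mathrm{ab}}$ because the stabilizer is affine. So our pairing is the pullback of a polarization of $H_1(G_b^{\mathrm{ab}},\BQ)$. For this polarization, the subspace
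\[
F^0H_1(G_b^{\mathrm{ab}},\BC)=\ker\big(H_1(G_b^{\mathrm{ab}},\BC)\to\Lie G_b^{\mathrm{ab}}\big)
\]
is its own orthogonal complement. It does not contain the image of $\gamma$. By strictness, $F^0\Gamma_\BC$ maps onto it. The claim follows.

\emph{Step 3: reduction to mixed Hodge structures.} Take $\gamma$ and $\alpha$ as in Step 2. Apply Lemma \ref{crit} to the complex with
\[
M^{-k}=\CP_k,\qquad F^pM^{-k}=F^{p+k}\CP_k,
\]
and differential $T_\gamma$. Fix a composite $\Psi$. Let $Q$ be the mixed Hodge module obtained from $\BQ_X[\dim X]$ by the same sequence of functors, taken with respect to $f_1,\dots,f_r$. It is supported on $X_b$. Nearby and vanishing cycles commute with projective direct images \cite[Theorem 2.14]{S2}, so
\[
\Psi\CP_k=\BH^{k-g}(X_b,Q)_\BC
\]
as filtered vector spaces, up to a shift independent of $k$.

On the underlying constructible complexes, nearby and vanishing cycles commute with multiplication by classes in $H^*(X_U,\BC)$. Hence $\Psi(\alpha)$ is, up to sign, cup product with $\alpha\in H^1(X_b,\BC)$. The cup product
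\[
H^1(X_b,\BQ)\otimes\BH^{k-g}(X_b,Q)\to\BH^{k+1-g}(X_b,Q)
\]
is a morphism of mixed Hodge structures \cite[Section 4]{S2}. Since $\alpha\in F^1$, the map $\Psi(\alpha)$ sends $F^p\Psi\CP_k$ into $F^{p+1}\Psi\CP_{k+1}$. By \eqref{cliff}, it is therefore a filtered contracting homotopy of $\Psi M^\bullet$.

So $M_b^\bullet$ is filtered exact, and its associated graded complex $(\bP_\bullet,\iota_{\xi_\gamma})$ is exact at $b$. To define $\Xi$, take the $\xi_\gamma$ with $\gamma$ in a subspace of $\Gamma_\BC$ that maps isomorphically onto $\Lie G_b^{\mathrm{ab}}$.
\end{proof}

\begin{rmk}
The class $\alpha$ lies in $F^1$ on the fiber $X_b$, but usually not on nearby fibers. So it need not raise the Hodge filtration of $\CP_k$ itself. This is why Lemma \ref{crit} is needed.
\end{rmk}

\subsection{Koszul sheaves}
Let $E$ be a bounded complex of graded $\Sym T_B$-modules. Suppose that the sections of $\Fg$ act on it, $\CO_B$-linearly, by module endomorphisms $\iota_\xi$ of degree and level $-1$ that anticommute with each other and with the differential. Define
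\[
\Kos(E)=\big(\DR(E)\otimes\Sym\Fg^\vee,\ d-u^a\iota_a\big),
\]
where the generators $u^a$ of $\Sym\Fg^\vee$ have degree two and level one. A superscript $w$ denotes the part of level $w$. By \eqref{aug}, the part of grade $w$ of the sheaf \eqref{M} is
\begin{equation}\label{Mkos}
\CM_h^w=\CH^{2w+h}\big(\Kos(\bN)^w\big).
\end{equation}

The construction also applies to $\CH E=\bigoplus_i\CH^i(E)[-i]$. The complex $\Kos(\CH E)$ is the direct sum of the subcomplexes
\[
\Kos_k(\CH E)=\bigoplus_{i+j=k}\DR(\CH^i(E))[-i]\otimes\Sym^j\Fg^\vee.
\]
We call $E$ \emph{linear} if $\Kos_k(\CH E)^w$ has cohomology only in degree $k+w$, for all $k$ and $w$.

\begin{lem}\label{lin}
If $E$ is linear, there are isomorphisms
\[
\CH^{k+w}\big(\Kos(E)^w\big)\cong\CH^{k+w}\big(\Kos_k(\CH E)^w\big).
\]
They are natural in $E$ and commute with multiplication by $u^a$ and by $dt_i$.
\end{lem}

\begin{proof}
Contraction sends $\tau_{\le i}E$ into $\tau_{\le i-1}E$. Hence
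\[
Q_k=\bigoplus_j\DR(\tau_{\le k-j}E)\otimes\Sym^j\Fg^\vee
\]
is a subcomplex of $\Kos(E)$. This filtration is exhaustive and bounded below. The natural map $Q_k/Q_{k-1}\to\Kos_k(\CH E)$ is a quasi-isomorphism. By linearity, $Q_k^w$ therefore represents $\tau_{\le k+w}\Kos(E)^w$, which gives the isomorphism. The last assertion holds because $u^aQ_k\subset Q_{k+1}$ and $dt_i\wedge Q_k\subset Q_k$.
\end{proof}

Write $\bP=\CH\bN$. We regroup the pieces of $\Kos(\bP)$ into complexes of graded $\Sym\Fg^\vee$-modules
\begin{equation}\label{Ch}
\CC_h=\bigoplus_w\Kos_{w+h}(\bP)^w[2w+h]=\Big(\bigoplus_p\CG_{p+h,p}[p]\otimes\Sym\Fg^\vee,\ d-u^a\iota_a\Big).
\end{equation}
On the right, $u^a$ has cohomological degree zero, and the sum over $p$ is finite.

\begin{prop}\label{acyclic}
If $f$ is $\delta$-regular, then $\CC_h$ has cohomology only in degree zero. Equivalently, $\bN$ is linear. The sheaf $\CH^0(\CC_h)$ on the total space of $\Fg$ is zero or Cohen--Macaulay of dimension $r$.
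\end{prop}

\begin{proof}
View $\CC_h$ as a complex of coherent analytic sheaves on the total space of $\Fg$, a manifold of dimension $r+g$. This passage is exact, and it is faithful on graded modules. The complex is an iterated extension of the pullbacks of the $\CG_{p+h,p}[p]$. By Corollary \ref{amp}, it is locally quasi-isomorphic to a complex of vector bundles in degrees $-g,\dots,0$.

Let $\Sigma$ be the support of its cohomology. This is a closed conical analytic subset. Fix $b\in B$, and let $\xi\in\Xi$ be a nonzero section as in Theorem \ref{exact}. The derived restriction of $\CC_h$ to the graph of $\xi$ is a direct summand of the total complex of $\DR(\bP_\bullet,\iota_\xi)$. Hence it is exact at $b$, and $\xi(b)\notin\Sigma$ by Nakayama's lemma. So the cone $\Sigma\cap\Fg_b$ has no nonzero point on a linear subspace of dimension $g-\delta(b)$. It follows that
\[
\dim(\Sigma\cap\Fg_b)\le\delta(b).
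\]
By $\delta$-regularity, $\dim\Sigma\le r$, so $\Sigma$ has codimension at least $g$.

A complex of free modules of length $g$ over a regular local ring, whose cohomology is supported in codimension at least $g$, is a resolution of its last cohomology module. This is the acyclicity lemma of Peskine and Szpiro \cite{PS}. By the Auslander--Buchsbaum formula, that module is zero or Cohen--Macaulay of codimension $g$.
\end{proof}

\begin{thm}\label{koszul}
A weak abelian fibration is $\delta$-regular if and only if every nonzero $\CM_h$ is Cohen--Macaulay of dimension $r$. In that case $\CM_h\cong\CC_h$ in the graded derived category, and
\[
\mathbf L0^*\CM_h\cong\bigoplus_p\CG_{p+h,p}[p].
\]
\end{thm}

\begin{proof}
Suppose that $f$ is $\delta$-regular. Then \eqref{Mkos}, Lemma \ref{lin} and Proposition \ref{acyclic} give $\CM_h\cong\CH^0(\CC_h)\cong\CC_h$. The derived restriction of $\CC_h$ is obtained by setting $u=0$ in \eqref{Ch}.

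Conversely, let $\xi\in\Lie G_b^{\mathrm{aff}}$. By Borel's fixed point theorem, $\xi$ vanishes at some $x\in X_b$. The derived fiber at $\xi$ of the direct image in \eqref{M} is the hypercohomology of $(\Omega_X^{-\bullet}|_{X_b},\iota_\xi)$. The constant function $1$ defines a class there, and evaluation at $x$ shows that it is nonzero. Thus the union of the supports of the $\CM_h$ contains $\bigcup_b\Lie G_b^{\mathrm{aff}}$. This set has dimension at most $r$ exactly when $f$ is $\delta$-regular.
\end{proof}

\section{Comparison of the two filtrations}
In this section $f$ is $\delta$-regular. Until Section \ref{sec:main} we work on a coordinate polydisc with a frame of $\Fg$. Let $\Lambda^l$ be the space of polynomials of degree $l$ in the odd variables $\theta^a$. Let $\Theta^\bullet$ be the decreasing filtration by degree in $\theta$.

\subsection{Lie derivatives}
The differential $d_0$ differs from the Koszul differential by the term $\theta^aL_a$. We first show that this term causes no cancellation. Let $\bN[\theta]$ carry the differential $d+\theta^aL_a$.

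\begin{lem}\label{lie}
We have $\gr_\Theta^l\CH^k(\bN[\theta])=\Lambda^l\otimes\bP_{k-l}$.
\end{lem}

\begin{proof}
Let $E$ be one of $\CN$, $F^p\CN$ and $\gr^p_F\CN$. Consider the spectral sequence of $(E[\theta],d+\theta^aL_a)$ for the filtration $\Theta$. Its first page is $\Lambda^\bullet\otimes\CH^\bullet(E)$.

For $E=\CN$ it degenerates there, because $d+\theta^aL_a$ is conjugate to $d$ by $e^{\theta^a\iota_a}$. By Theorem \ref{saito}(1), the first page for $F^p\CN$ injects into the first page for $\CN$, so it degenerates as well. It also surjects onto the first page for $\gr^p_F\CN$, so that spectral sequence degenerates too.
\end{proof}

\begin{prop}\label{grrow}
We have
\[
\gr^l_\Theta R^kf_*\Omega^w_\FX=\Lambda^l\otimes\CM^w_{k-l-w}.
\]
\end{prop}

\begin{proof}
The map \eqref{aug} gives a $\Theta$-filtered quasi-isomorphism
\[
\Kos(\bN[\theta])\to(\CK,d_0).
\]
By Lemma \ref{lie}, the complex $\Kos_k(\CH(\bN[\theta]))^w$ has a finite filtration with quotients
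\[
\Lambda^l\otimes\Kos_{k-l}(\bP)^w[-l].
\]
By Proposition \ref{acyclic}, all of them have cohomology only in degree $k+w$. Hence $\bN[\theta]$ is linear, and the projection to the quotient with $l=0$ is surjective on cohomology. By the naturality in Lemma \ref{lin}, the map
\[
\Kos(\bN[\theta])\to\Kos(\bN)
\]
that sets $\theta=0$ is surjective on cohomology.

The spectral sequence of $(\Kos(\bN[\theta]),\Theta)$ has first page $\Lambda^\bullet\otimes\CH^\bullet(\Kos(\bN))$. We have just shown that all its differentials vanish on the part with $l=0$. They are $\Lambda^\bullet$-linear, so they vanish. Now use \eqref{Mkos}.
\end{proof}

\subsection{The complexes $\CE_k$}
\begin{prop}\label{conc}
The complex $(\CE_k)_\cD$ has cohomology only in degree $r$.
\end{prop}

\begin{proof}
Give $x\otimes D$ index $w+l-m$ when $x\in\Theta^lR^kf_*\Omega_\FX^w$ and $D$ has order at most $m$. The elements of index at least $s$ span a subcomplex of $(\CE_k)_\cD$, because $d_1$ raises $w$ by one and lowers $l$ by at most one. This decreasing filtration is exhaustive, and it is zero for large $s$. So it suffices to prove the assertion for the associated graded complex.

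Let $\eta_1,\dots,\eta_r$ be the symbols of the vector fields $\partial/\partial t_i$ in the factor $\cD_B$. By \eqref{weil} and Proposition \ref{grrow}, the associated graded complex is
\begin{equation}\label{T1}
\bigoplus_{l,w}\Lambda^l\otimes\CM^w_{k-l-w}[\eta],\qquad\text{with differential}\quad u^a\frac{\partial}{\partial\theta^a}+\sum_i\eta_i\,df_i\wedge,
\end{equation}
where the $(l,w)$-summand has degree $w$. We may replace $df_i\wedge$ by $dt_i\wedge$ here. Indeed, the differential of $\DR(\bN)$ is $\bar\partial+\sum\partial_i(dt_i-df_i)\wedge$. Differentiation in the polynomial variable $\partial_i$ is therefore a homotopy between the two operators on $\Kos(\bN)$.

The operators $u^a$ and $dt_i$ act on $\bigoplus_h\CC_h$ with cohomological degree zero. By Proposition \ref{acyclic} and Lemma \ref{lin}, the maps
\[
\CC_h\leftarrow\tau_{\le0}\CC_h\to\CM_h
\]
are quasi-isomorphisms compatible with these operators. For a fixed index, only finitely many $w$ contribute. So we can replace $\CM$ by $\CC$ in \eqref{T1} and take the total complex. The result is
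\begin{equation}\label{T2}
\bigoplus_{i+j+l=k}\ \bigoplus_e\ \Lambda^l\otimes\Sym^j\Fg^\vee\otimes\Omega_B^e\otimes\bP_i[\eta],
\end{equation}
where the displayed summand has degree $e+j$. Up to signs, its differential is
\[
u^a\frac{\partial}{\partial\theta^a}-u^a\iota_a+\sum_{\nu=1}^r(\partial_\nu+\eta_\nu)\,dt_\nu\wedge.
\]

Filter \eqref{T2} by $j+l$. This filtration is finite, and $u^a\iota_a$ vanishes on its graded pieces. Each piece with $j+l>0$ is exact, since it is a tensor product with a positive-degree strand of the Koszul complex $(\BC[\theta,u],u^a\partial/\partial\theta^a)$. The remaining piece is the Koszul complex of the elements $\partial_\nu+\eta_\nu$ acting on $\bP_k[\eta]$. They form a regular sequence, because they are monic in distinct polynomial variables. So the cohomology lies in degree $r$.
\end{proof}

\subsection{The main theorem}\label{sec:main}
\begin{thm}\label{main}
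Let $f:X\to B$ be a $\delta$-regular fibration.
\begin{enumerate}
\item The inclusion $\CK_{\le k}\to\CK$ represents $\ptau_{\le k+r}Rf_*\BC_X\to Rf_*\BC_X$.
\item $\CE_k[r]\cong\pH^{k+r}(Rf_*\BC_X)$.
\item Let $U\subset B$ be a Stein open set. Then $P_kH^d(X_U,\BC)$ is the space of classes represented by closed elements of $\Gamma(U,F^{d-k}\CK)$. The spectral sequence
\[
E_1^{w,k}=\BH^k(X_U,\Omega^w_\FX)\Longrightarrow H^{w+k}(X_U,\BC)
\]
has $E_2^{w,k}=\mathrm{Gr}^P_kH^{w+k}(X_U,\BC)$ and degenerates there.
\end{enumerate}
\end{thm}

\begin{proof}
By \eqref{row} and Proposition \ref{conc}, the complex $(\CK_{\le k}/\CK_{\le k-1})_\cD$ has cohomology only in degree $k+r$. Hence $(\CK_{\le k})_\cD$ represents the ordinary truncation $\tau_{\le k+r}\CK_\cD$. By Lemma \ref{contract}, $\CK_\cD\to\CA_\cD$ is a quasi-isomorphism. So these complexes have holonomic cohomology. The functor $-\otimes^{\mathbf L}_{\cD_B}\CO_B$ sends holonomic right modules to perverse sheaves. Thus \eqref{induced} gives (1) and (2).

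For (3), the sheaves $\CK^{w,k}$ are fine, and their $d_0$-cohomology sheaves are coherent. By Cartan's Theorem B and induction on $k$, the kernels and images of $d_0$ have no higher cohomology on $U$. So $\Gamma(U,\CK_{\le k})$ computes the hypercohomology of $\CK_{\le k}$, and $E_1^{w,k}=\Gamma(U,R^kf_*\Omega_\FX^w)$. A closed element of total degree $d$ belongs to $\CK_{\le k}$ if and only if it belongs to $F^{d-k}\CK$. This proves the first assertion.

Moreover, $E_2^{w,k}=\BH^w(U,\CE_k)$. By (2) and the decomposition theorem, every class in this group lifts to $\BH^{w+k}(U,\CK_{\le k})$, and the group equals $\mathrm{Gr}_k^PH^{w+k}(X_U,\BC)$. So all later differentials vanish.
\end{proof}

\begin{rmk}
The hypothesis of $\delta$-regularity cannot be dropped. Take a semistable degeneration of abelian surfaces over a disc, in which three components $D_1,D_2,D_3$ of the special fiber meet. The classes $[D_1]$ and $[D_2]$ vanish on a general fiber, so they lie in $P_1H^2$. Their product is nonzero, since it has positive degree on $D_3$. But $P_2H^4=0$ by Artin vanishing. In view of \eqref{prod}, Theorem \ref{main} fails here.
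\end{rmk}

\section{Applications}
\subsection{Cup products and Chern classes}
\begin{cor}\label{mult}
For a $\delta$-regular fibration, $(\CK,\CK_{\le\bullet})$ is a filtered sheaf of commutative differential graded algebras that represents $Rf_*\BC_X$, its cup product, and its perverse truncations. In particular, the perverse filtration is multiplicative on $H^*(X_U,\BC)$ for every open set $U\subset B$, and on the cohomology of every fiber.
\end{cor}

\begin{proof}
Combine Theorem \ref{main}(1) with \eqref{prod}, and take hypercohomology or stalks.
\end{proof}

The algebra $\CK$ depends only on the vector fields. So the next statement requires no equivariance for the algebraic group $G$. The difference is already visible on an abelian variety, where a nontrivial line bundle of degree zero is equivariant for the Lie algebra but not for the group.

\begin{cor}\label{chern}
Let $f$ be a $\delta$-regular fibration, and let $E$ be a holomorphic vector bundle on $X$. Suppose that the local sections $\xi$ of $\Fg$ lift to commuting holomorphic derivations $L^E_\xi$ of $E$, depending $\CO_B$-linearly on $\xi$. Then $c_k(E)\in P_kH^{2k}(X,\BC)$.
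\end{cor}

\begin{proof}
Let $\nabla$ be a Chern connection on $E$. The formula
\[
s\mapsto\nabla s+\theta^aL_a^Es
\]
is independent of the frame. It defines a connection on $E$ over the differential graded algebra on $X$ whose direct image is $\CK$. Its part of level zero is $\bar\partial+\theta^aL^E_a$, which has square zero by hypothesis. So its curvature lies in $F^1$. The $k$-th Chern form is then a closed global section of $F^k\CK$ of degree $2k$, and hence a section of $\CK_{\le k}$. Setting $\theta=u=0$ gives the $k$-th Chern form of $\nabla$.
\end{proof}

\subsection{Lagrangian fibrations}
We check that Theorem \ref{koszul} specializes to the known perverse--Hodge symmetry.

\begin{cor}[\cite{SY1,SY2,Sch}]\label{sym}
Let $f$ be a $\delta$-regular fibration that is Lagrangian, with $\Fg=\Omega^1_B$ acting by Hamiltonian vector fields. Then
\[
\CG_{k,p}[-k]\cong\CG_{p,k}[-p].
\]
If $B$ is projective, then $\dim\mathrm{Gr}^P_kH^{k+j}(X,\BC)=h^{k,j}(X)$.
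\end{cor}

\begin{proof}
Here $g=r$. The symplectic form and its volume form give isomorphisms
\[
\Omega_X^p\cong\wedge^pT_X\cong\Omega_X^{2r-p}.
\]
Up to sign, they turn contraction with the Hamiltonian field of $f_i$ into $df_i\wedge$. So they identify the Koszul complex in \eqref{M} with the complex computing $\bN$. This gives
\[
\CM_h^w\cong\omega_B\otimes\gr_F^{r-w}\CP_{r+h}.
\]
Computing $\mathbf L0^*$ with the Koszul resolution, we find that its part of grade $p$ is $\CG_{r+h,2r-p}[r]$. Theorem \ref{koszul} now says that
\[
\CG_{k,p}[p]\cong\CG_{r+k-p,\,2r-p}[r].
\]
Applying Theorem \ref{saito}(2) before and after this isomorphism, we obtain
\[
\CG_{k,p}\cong\CG_{2r-k,\,p+r-k}\cong\CG_{2r-p,\,k+r-p}[k-p]\cong\CG_{p,k}[k-p].
\]
For the last assertion, sum over $p$ and take hypercohomology. On one side use Theorem \ref{saito}(3). On the other use the degeneration of the Hodge spectral sequence of $\CP_k$ \cite{S1}.
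\end{proof}

\subsection{Hilbert schemes of fibered surfaces}\label{sec:hilb}
Let $\pi:S\to C$ be a proper surjective morphism with connected fibers from a smooth quasi-projective surface to a smooth curve. Let $T\subset C$ be its finite set of critical values.

\begin{lem}\label{group}
Suppose that the general fiber of $\pi$ has genus one. There is a smooth quasi-projective commutative group scheme $J\to C$ acting on $S$, which is the Jacobian over $C\setminus T$ and has fiber $\mathbb G_a$ over each point of $T$.
\end{lem}

\begin{proof}
Let $J_0$ be the identity component of the N\'eron model of the Jacobian. Let $J_m$ be obtained from $J_0$ by $m\ge1$ successive dilatations at the origins of the fibers over $T$ \cite[Section 3.2]{BLR}. It is smooth and quasi-projective, it has the required fibers, and
\[
\Lie J_m=(\Lie J_0)(-mT).
\]
Over $C\setminus T$ the surface is a $J_0$-torsor. So local sections of $\Lie J_0$ give rational vector fields on $S$, with poles only over $T$. For large $m$, the sections of $\Lie J_m$ give regular vector fields. These are complete because $\pi$ is proper.

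The map $\exp:\Lie J_m\to J_m$ is a surjective local biholomorphism. Composing its local inverses with the time-one flow extends the action holomorphically to $J_m\times_CS$. The extensions agree because they agree over $C\setminus T$. A rational map that extends holomorphically is a morphism, so $J=J_m$ works.
\end{proof}

\begin{thm}\label{hilb}
For $n\ge2$, the four conditions of Theorem \ref{D} are equivalent.
\end{thm}

\begin{proof}
(1)$\Rightarrow$(2). The map $\pi_n$ is projective with connected fibers. The punctual Hilbert scheme of length $m$ has dimension $m-1$. Stratifying by the support, we see that every fiber of $\pi_n$ has dimension $n$. Hence $\pi_n$ is flat.

Let $G\to C^{(n)}$ be the Weil restriction of $J$ along the universal divisor, so that $G(D)=\mathrm{Hom}_C(D,J)$ for a family of divisors $D$. It is a smooth separated commutative group scheme of relative dimension $n$ \cite[Section 7.6]{BLR}.

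If $Z$ is a family of subschemes with $\pi_n(Z)=D$, then the ideal of $D$ is the Fitting ideal of $\pi_*\CO_Z$. It annihilates this module, so $Z\subset S\times_CD$. A point of $G(D)$ is an automorphism of $S\times_CD$ over $D$. It moves $Z$ to a subscheme with the same module $\pi_*\CO_Z$. This defines an action of $G$ on $S^{[n]}$ over $C^{(n)}$.

Let $D=\sum n_ic_i$ with distinct points $c_i$. The fiber $G_D$ is an extension of $\prod J_{c_i}$ by a unipotent group. So it is connected, and
\[
G_D^{\mathrm{ab}}=\prod_{c_i\notin T}J_{c_i}.
\]
The stabilizer of $Z$ preserves the nonempty finite sets $Z\cap\pi^{-1}(c_i)$. Its image in $G_D^{\mathrm{ab}}$ is therefore finite, so the stabilizer is affine. Finally, $\delta(D)\ge i$ means that $D$ has at most $n-i$ distinct points outside $T$. This locus has dimension at most $n-i$. Thus $\pi_n$ is $\delta$-regular.

(2)$\Rightarrow$(3). This is Corollary \ref{mult}.

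(3)$\Rightarrow$(4). Take hypercohomology.

(4)$\Rightarrow$(1). This is \cite[Theorem 4.9]{Z2}.
\end{proof}

\begin{thebibliography}{dCFFM}

\bibitem[AF]{AF} D. Arinkin and R. Fedorov, \emph{Partial Fourier--Mukai transform for integrable systems with applications to Hitchin fibration}, Duke Math. J. 165 (2016).

\bibitem[BMSY]{BMSY} Y. Bae, D. Maulik, J. Shen, and Q. Yin, \emph{On generalized Beauville decompositions}, preprint (2024).

\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert, and M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[CL]{CL} J. Carrell and D. Lieberman, \emph{Holomorphic vector fields and Kaehler manifolds}, Invent. Math. 21 (1973).

\bibitem[dCFFM]{dCFFM} M. A. de Cataldo, A. Fernandez Herrero, R. Fringuelli, and M. Mauri, \emph{Hitchin fibrations are Ng\^o fibrations}, preprint (2025).

\bibitem[dCHM]{dCHM} M. A. de Cataldo, T. Hausel, and L. Migliorini, \emph{Topology of Hitchin systems and Hodge theory of character varieties: the case $A_1$}, Ann. of Math. 175 (2012).

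\bibitem[D]{D} P. Deligne, \emph{Th\'eorie de Hodge, II}, Publ. Math. IH\'ES 40 (1971).

\bibitem[HMMS]{HMMS} T. Hausel, A. Mellit, A. Minets, and O. Schiffmann, \emph{$P=W$ via $\mathcal H_2$}, arXiv:2209.05429.

\bibitem[K]{K} J. Kalkman, \emph{BRST model for equivariant cohomology and representatives for the equivariant Thom class}, Comm. Math. Phys. 153 (1993).

\bibitem[MS]{MS} D. Maulik and J. Shen, \emph{The $P=W$ conjecture for $\mathrm{GL}_n$}, Ann. of Math. 200 (2024).

\bibitem[MSY1]{MSY1} D. Maulik, J. Shen, and Q. Yin, \emph{Perverse filtrations and Fourier transforms}, Acta Math. 234 (2025).

\bibitem[MSY2]{MSY2} D. Maulik, J. Shen, and Q. Yin, \emph{Multiplicative decomposition theorem via deformation quantizations}, arXiv:2612.10076.

\bibitem[N]{N} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).

\bibitem[PS]{PS} C. Peskine and L. Szpiro, \emph{Dimension projective finie et cohomologie locale}, Publ. Math. IH\'ES 42 (1973).

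\bibitem[S1]{S1} M. Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS 24 (1988).

\bibitem[S2]{S2} M. Saito, \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990).

\bibitem[Sch]{Sch} C. Schnell, \emph{Hodge theory and Lagrangian fibrations on holomorphic symplectic manifolds}, arXiv:2303.05364.

\bibitem[SY1]{SY1} J. Shen and Q. Yin, \emph{Topology of Lagrangian fibrations and Hodge theory of hyper-K\"ahler manifolds}, Duke Math. J. 171 (2022).

\bibitem[SY2]{SY2} J. Shen and Q. Yin, \emph{Perverse-Hodge complexes for Lagrangian fibrations}, arXiv:2201.11283.

\bibitem[Su]{Su} T. Su, \emph{The $P=W$ conjecture for reductive groups}, arXiv:2611.39492.

\bibitem[WWY]{WWY} B. Wang, S. Wang, and C. Yu, \emph{Compatibility of perverse truncation of Ng\^o fibrations}, arXiv:2610.39945.

\bibitem[Z1]{Z1} Z. Zhang, \emph{Multiplicativity of perverse filtration for Hilbert schemes of fibered surfaces}, Adv. Math. 312 (2017).

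\bibitem[Z2]{Z2} Z. Zhang, \emph{Multiplicativity of perverse filtration for Hilbert schemes of fibered surfaces, II}, arXiv preprint (2019).

\end{thebibliography}
\end{document}
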